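\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{booktabs}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}

\title{Sporadic Points on $X_{1}(N)$ in Infinitely Many Non-CM Isogeny Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Elliptic curves without complex multiplication from infinitely many geometric isogeny classes are shown to give sporadic points on the modular curves $X_{1}(N)$. Such points are constructed on $X_{1}(5^{n})$ for every $n\ge 3$, and on $X_{1}(N)$ for a set of squarefree levels of positive density. They are zeros of $1+u$, where $u$ is a quotient of two Klein forms. A computation of orders at the cusps shows that $1+u$ has about $\mu/80$ zeros away from the cusps, where $\mu$ is the degree of the $j$-map. A determinant formed from iterates of Frobenius in characteristic $2$ shows that, at these levels, only finitely many points have degree less than $9\mu/680$. The curves of level $5^{n}$ have non-integral $j$-invariant at primes dividing explicit norms formed from the golden ratio, and these primes separate infinitely many isogeny classes.
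\end{abstract}

\maketitle
\numberwithin{equation}{section}
\allowdisplaybreaks

\section{Introduction}

The classification of torsion on elliptic curves over number fields is governed by the modular curves $X_{1}(N)/\Q$, whose noncuspidal points parameterize pairs $(E,P)$ with $P$ of exact order $N$. For $N\ge 3$, the map $j\colon X_{1}(N)\to\mathbb{P}^{1}$ has degree
$$
\mu_{N}=\frac{N^{2}}{2}\prod_{p\mid N}\left(1-\frac{1}{p^{2}}\right).
$$
By the work of Mazur \cite{Ma}, every torsion group that occurs over $\Q$ occurs for infinitely many $j$-invariants. Najman \cite{Na} found that this fails over cubic fields: the curve $X_{1}(21)$ has only finitely many cubic points, and one of them has $j=-140625/8$. Points of this kind are the main obstacle to extending the classification to higher degree.

\begin{Definition}\label{defsp}
For a smooth, projective, geometrically integral curve $X/\Q$, let $\delta(X)$ be the least $d$ such that $X$ has infinitely many closed points of degree $d$. A closed point of degree less than $\delta(X)$ is called sporadic. An algebraic number is a sporadic $j$-invariant if it is the $j$-invariant of a sporadic point on some $X_{1}(N)$.
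\end{Definition}

Sporadic points with complex multiplication (CM) are plentiful. Bourdon, Ejder, Liu, Odumodu and Viray \cite{BELOV} prove that every CM $j$-invariant is sporadic, and Clark, Genao, Pollack and Saia \cite{CGPS} prove that $X_{1}(N)$ has a sporadic CM point for all large $N$. Both results rest on the bounds of Abramovich \cite{Ab} and Frey \cite{Fr}, which give
\begin{equation}\label{af}
\delta(X_{1}(N))\ge \frac{7}{1600}\,\mu_{N}.
\end{equation}
No non-CM point on $X_{1}(N)$ of such small degree is known \cite{BN,DHNS}. The non-CM examples in the literature come from computations at individual levels, notably those of van Hoeij \cite{vH} and of Derickx and van Hoeij \cite{DvH}. To our knowledge, it has remained open whether there are infinitely many non-CM sporadic $j$-invariants at all. Bourdon and Najman \cite{BN} raise two questions in this direction. The first is whether the non-CM $\Q$-curves with sporadic $j$-invariant lie in finitely many $\overline{\Q}$-isogeny classes, and they prove this for points of odd degree. The second is whether one non-CM isogeny class can contain infinitely many sporadic $j$-invariants.

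This work settles the finiteness problem for isogeny classes of arbitrary non-CM curves.

\begin{Theorem}\label{mainth1}
Infinitely many $\overline{\Q}$-isogeny classes of elliptic curves without CM contain a curve with sporadic $j$-invariant. More precisely, for every $n\ge 3$ there are a noncuspidal sporadic point $\xi_{n}\in X_{1}(5^{n})$ and a prime $\ell\equiv 1\pmod{5^{n-1}}$ such that $j(\xi_{n})$ has negative valuation at a prime above $\ell$.
\end{Theorem}

The same construction applies to a positive proportion of all levels.

\begin{Theorem}\label{mainth2}
There is a constant $p_{0}\ge 5$ with the following property. If $N=5M$, where $M>1$ is squarefree and has no prime factor $p\le p_{0}$, then $X_{1}(N)$ has a noncuspidal sporadic point without CM. These points may be chosen so that each $\overline{\Q}$-isogeny class occurs for only finitely many $N$. In particular, the levels $N$ for which $X_{1}(N)$ has a noncuspidal non-CM sporadic point have positive lower density.
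\end{Theorem}

Each isogeny class in Theorem \ref{mainth1} also gives a positive answer to the second question of Bourdon and Najman. It answers as well the question, recalled in \cite[Section 10]{DHNS}, of whether a non-CM sporadic point can have sporadic lifts to infinitely many curves $X_{1}(N)$.

\begin{Corollary}\label{lifts}
Let $n\ge 3$. For every $m\ge n$, all points of $X_{1}(5^{m})$ above $\xi_{n}$ are sporadic. The isogeny class attached to $\xi_{n}$ contains infinitely many sporadic $j$-invariants.
\end{Corollary}

\begin{Remark}
All of our points come from the single family
\begin{equation}\label{fam}
E_{s}\colon\ y^{2}+(1-t)xy-ty=x^{3}-tx^{2},\qquad t=-(s^{2}-s+1),
\end{equation}
at parameters $s$ for which the point $(-1,s)$ has order $N/5$. The degrees of their $j$-invariants tend to infinity with $N$, so there is no conflict with the finiteness in bounded degree studied in \cite{BELOV}. We make no claim that these curves are $\Q$-curves, and we do not decide the first question of \cite{BN} in that restricted form.
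\end{Remark}

The proofs compare two constants. Van Hoeij \cite{vH} observed experimentally that points of low degree can be found by solving $f=\pm1$ for randomly chosen modular units $f$. We exhibit one unit $u$ at each odd level $N>25$ divisible by $5$ for which the noncuspidal part of the fiber $u=-1$ has degree about $\mu_{N}/80$. We then replace the constant in \eqref{af}, at the levels in question, by $9/680$. The argument succeeds because
\begin{equation}\label{gap}
\frac{9}{680}-\frac{1}{80}=\frac{1}{1360}>0.
\end{equation}

The paper proceeds as follows. In Section \ref{unit}, we construct $u$ from Klein forms and determine the order of $1+u$ at every cusp. In Section \ref{lower}, we use the supersingular points in characteristic $2$ to bound the degrees of linear systems on $X_{1}(N)$, and we combine this with a theorem of Kadets and Vogt to bound $\delta(X_{1}(N))$. The results stated above are proven in Section \ref{apps}. Section \ref{comp} compares our degree formula with the tables of van Hoeij.

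\section{Construction of a modular unit in terms of Klein forms}\label{unit}

Write $e(x)=e^{2\pi i x}$ and $q=e(\tau)$, and let
$$
\Theta(z)=(1-z)\prod_{n=1}^{\infty}(1-q^{n}z)(1-q^{n}z^{-1}).
$$
For $m\in\Z$ one has
\begin{equation}\label{theta}
\Theta(q^{m}z)=(-1)^{m}q^{-m(m-1)/2}z^{-m}\Theta(z),\qquad \Theta(z^{-1})=-z^{-1}\Theta(z).
\end{equation}
The Klein form attached to $a=(a_{1},a_{2})\in\Q^{2}-\Z^{2}$ is, up to a constant factor,
$$
K_{a}(\tau)=e^{\pi i(a_{1}-1)(a_{1}\tau+a_{2})}\,\Theta\big(e(a_{1}\tau+a_{2})\big)\prod_{n=1}^{\infty}(1-q^{n})^{-2}.
$$
Let $B(x)$ be the function of period $1$ that equals $x^{2}-x+\frac16$ on $[0,1]$.

\begin{Lemma}[{\cite[Chapter 2]{KL}}]\label{klf}
The function $K_{a}$ is holomorphic and nonvanishing on the upper half plane, and the following hold.
\begin{enumerate}[(1)]
\item If $\gamma\in{\rm SL}_{2}(\Z)$ has bottom row $(\gamma_{3},\gamma_{4})$, then $K_{a}(\gamma\tau)=(\gamma_{3}\tau+\gamma_{4})^{-1}K_{a\gamma}(\tau)$.
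\item The leading exponent of $q$ in $K_{a}$ is $\ord_{q}K_{a}=\frac12B(a_{1})-\frac1{12}$.
\end{enumerate}
\end{Lemma}

Throughout this section, $N=5M$ with $M>5$ odd. For integers $c,k$ with $\gcd(c,k,N)=1$, put $a=(c/N,k/N)$ and $z=e((c\tau+k)/N)$. Then $z$ is a point of order $N$ on $\C^{\times}/q^{\Z}$, and $z^{N}=q^{c}$. Since $(M+5)^{2}-(M-5)^{2}=4N$, we have
\begin{equation}\label{defu}
u_{c,k}(\tau):=\frac{K_{(M+5)a}(\tau)}{K_{(M-5)a}(\tau)}=z^{2c-5}\,\frac{\Theta(z^{M+5})}{\Theta(z^{M-5})}.
\end{equation}

\begin{Lemma}\label{modu}
There is a function $u\in\Q(X_{1}(N))$, with divisor supported on the cusps, whose value at $(\C^{\times}/q^{\Z},z)$ is $u_{c,k}(\tau)$.
\end{Lemma}

\begin{proof}
The right side of \eqref{defu} is unchanged by $k\mapsto k+N$. The substitution $c\mapsto c+N$ replaces $z$ by $qz$. It multiplies the monomial in \eqref{defu} by $q^{2c+2N-5}z^{2N}$ and, by \eqref{theta}, the theta quotient by $q^{5-2N}z^{-4N}$. The product of these factors is $q^{2c}z^{-2N}=1$. Hence $u_{c,k}$ depends only on $(c,k)$ modulo $N$. By Lemma \ref{klf}, $u_{c,k}(\gamma\tau)=u_{(c,k)\gamma}(\tau)$ for all $\gamma\in{\rm SL}_{2}(\Z)$, so \eqref{defu} defines a modular unit on $X_{1}(N)$. Its expansion $u_{1,0}$ at the Tate curve with the point $q^{1/N}$ has rational coefficients. Therefore $u$ is defined over $\Q$; see, e.g., \cite{St}.
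\end{proof}

For $r\in\Z/5\Z$, define
$$
G_{r}(x)=\frac12B\left(x+\frac r5\right)-\frac12B\left(x-\frac r5\right).
$$
These functions are odd, $G_{-r}=-G_{r}$, and
\begin{equation}\label{tent}
G_{1}(x)=-\frac15\min(3x,\,1-2x),\qquad G_{2}(x)=-\frac15\min(x,\,2-4x),\qquad 0\le x\le\frac12.
\end{equation}
Define continuous functions $F_{r}$ of period $1$ by their values for $0\le y\le 1$:
$$
F_{r}(y)=\max\big(0,-G_{r}(5y)\big)\quad(r\ne0),\qquad F_{0}(y)=-\max\big(0,\min(5y-2,\,3-5y)\big).
$$

\begin{Lemma}\label{orders}
Whenever $\gcd(c,k,N)=1$, one has $\ord_{q}(1+u_{c,k})=-F_{c}(c/N)$.
\end{Lemma}

\begin{proof}
We may assume that $0\le c<N$. By Lemma \ref{klf} (2), $\ord_{q}u_{c,k}=G_{c}(c/M)$.

First suppose that $5\nmid c$. By \eqref{tent}, $G_{c}$ vanishes only on $\frac12\Z$. Since $M$ is odd, $u_{c,k}$ has nonzero order unless $M\mid c$, and the claim is immediate when the order is nonzero. Suppose that $c=Mb$ with $b\in\Z$, and put $m=\lfloor c/5\rfloor$. Then $z^{M\pm5}=q^{m\pm b}z_{\pm}$ with $0<\ord_{q}z_{\pm}<1$, so each $\Theta(z_{\pm})$ has leading term $1$. The signs $(-1)^{m\pm b}$ arising from \eqref{theta} cancel. The constant term of $u_{c,k}$ is thus an $N$th root of unity. It differs from $-1$ because $N$ is odd, so $\ord_{q}(1+u_{c,k})=0$, as required.

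Now suppose that $c=5m$. Then $\zeta=e(k/5)$ is a primitive fifth root of unity and $z^{M}=\zeta q^{m}$. With $w=z^{5}$, equations \eqref{theta} and \eqref{defu} give
$$
u_{c,k}=w^{2m-1}\frac{\Theta(q^{m}\zeta w)}{\Theta(q^{m}\zeta/w)}=w^{-1}\frac{\Theta(\zeta w)}{\Theta(\zeta/w)}=-\zeta^{-1}\frac{\Theta(\zeta w)}{\Theta(\zeta^{-1}w)}.
$$
Write $c/M=b+x$ with $b\in\{0,\ldots,4\}$ and $0\le x<1$. Then $w=q^{b}v$ with $v=e(k/M)q^{x}$, and
\begin{equation}\label{uexp}
u_{c,k}=-\zeta^{-1-2b}\,\frac{\Theta(\zeta v)}{\Theta(\zeta^{-1}v)}.
\end{equation}
If $x>0$, the last quotient equals $1-(\zeta-\zeta^{-1})(v-q/v)$ up to terms of order greater than $\min(x,1-x)$, and $x\ne\frac12$. Moreover, $\zeta^{-1-2b}=1$ exactly when $b=2$. So $\ord_{q}(1+u_{c,k})$ is $\min(x,1-x)$ for $b=2$, and $0$ otherwise. This agrees with $-F_{0}(c/N)$.

If $x=0$, then $v$ is a root of unity of odd order, and $v\ne\zeta^{\pm1}$ because $z$ has order $N$. The constant term of \eqref{uexp} equals $-1$ if and only if
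$$
(\zeta^{2b}-\zeta)\,v=\zeta^{2b+1}-1.
$$
For $b=3$ there is no solution. For $b=0,1,2,4$ the solutions are, respectively, $-1$, $1+\zeta+\zeta^{-1}$, $0$ and $\zeta+\zeta^{-1}$. None of these is a root of unity of odd order. Hence $\ord_{q}(1+u_{c,k})=0=-F_{0}(c/N)$.
\end{proof}

\begin{Definition}
Let $D_{N}$ be the part of the divisor of $1+u$ supported away from the cusps.
\end{Definition}

By Lemma \ref{modu}, $D_{N}$ is effective and defined over $\Q$. Every closed point in its support therefore has degree at most $\deg D_{N}$. Write $\omega(N)$ for the number of primes dividing $N$.

\begin{Theorem}\label{degree}
For $N=5M$ with $M>5$ odd,
$$
\left|\deg D_{N}-\frac{\mu_{N}}{80}\right|\le 17\cdot2^{\omega(N)}.
$$
Moreover, $\deg D_{125}=90$.
\end{Theorem}

\begin{proof}
The cosets of $\pm\Gamma_{1}(N)$ in ${\rm SL}_{2}(\Z)$ correspond to the pairs $\pm(c,k)$ modulo $N$ with $\gcd(c,k,N)=1$. The sum of the orders of a function at the cusps is the sum of its $q$-orders over these cosets. A principal divisor has degree $0$, so Lemma \ref{orders} gives
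\begin{equation}\label{exact}
\deg D_{N}=\frac12\sum_{\substack{c,k\bmod N\\ \gcd(c,k,N)=1}}F_{c}\left(\frac cN\right).
\end{equation}
Put $\kappa_{0}=4/5$ and $\kappa_{r}=1$ for $r\ne0$. By inclusion and exclusion,
\begin{equation}\label{sieve}
\deg D_{N}=\sum_{d}(-1)^{\omega(d)}\frac{N}{2d}\sum_{r\bmod5}\kappa_{r}\sum_{\substack{c\bmod N\\ d\mid c,\ c\equiv r\bmod5}}F_{r}\left(\frac cN\right),
\end{equation}
where $d$ runs over the $2^{\omega(N)-1}$ squarefree divisors of $N$ prime to $5$. In the inner sum, $c/N$ runs over a coset of $\frac1n\Z/\Z$, where $n=N/(5d)$.

Let $F$ be continuous, piecewise linear and of period $1$, and suppose that its slope jumps by $J_{i}$ at $y_{i}$. Then $\sum J_{i}=0$, and comparison of second derivatives shows that $F(y)=\int_{0}^{1}F-\frac12\sum J_{i}B(y-y_{i})$. Since $\sum_{h\bmod n}B(y+h/n)=B(ny)/n$ and $|B-\frac1{24}|\le\frac18$, it follows that
\begin{equation}\label{riemann}
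\left|\sum_{h\bmod n}F\left(y+\frac hn\right)-n\int_{0}^{1}F\right|\le\frac1{16n}\sum_{i}|J_{i}|.
\end{equation}
By \eqref{tent}, the integrals of $F_{\pm1}$, $F_{\pm2}$ and $F_{0}$ are $\frac3{100}$, $\frac2{100}$ and $-\frac1{20}$. Thus $\sum_{r}\kappa_{r}\int_{0}^{1}F_{r}=\frac1{10}-\frac1{25}=\frac3{50}$, and the main term of \eqref{sieve} is
$$
\frac3{50}\cdot\frac{N^{2}}{10}\prod_{p\mid N,\ p\ne5}\left(1-\frac1{p^{2}}\right)=\frac3{500}\cdot\frac{25}{12}\,\mu_{N}=\frac{\mu_{N}}{80}.
$$
The sum $\sum|J_{i}|$ equals $50$ for each $F_{r}$ with $r\ne0$, and $20$ for $F_{0}$. By \eqref{riemann}, each $d$ contributes an error of at most $\frac52\cdot\frac{4\cdot50+16}{16}<34$. This proves the estimate.

For $N=125$, the values of $125F_{c}(c/125)$ are $3,13,3$ at $c=1,6,11$ and $2,7,2$ at $c=2,7,12$. They recur under $c\mapsto\pm c+25h$, and the remaining terms with $5\nmid c$ vanish. The terms with $5\nmid c$ therefore sum to $10\cdot30/125=12/5$. The nonzero terms with $5\mid c$ occur at $c=55,60,65,70$ and sum to $-6/5$. By \eqref{exact}, $\deg D_{125}=\frac12\left(125\cdot\frac{12}5-100\cdot\frac65\right)=90$.
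\end{proof}

\section{Supersingular points and lower bounds for $\delta(X_{1}(N))$}\label{lower}

The use of supersingular points to bound the gonality of modular curves goes back to Ogg \cite{Og}; see \cite{BGGP} for the twist of Frobenius by a diamond operator. We apply it to linear systems of higher dimension by means of a determinant in the style of St\"ohr and Voloch \cite{SV}. Related bounds for curves in projective space over a finite field appear in \cite{AB,Ho}.

\begin{Lemma}\label{frob}
Let $N\ge5$ be odd, and let $L$ be a line bundle on $X_{1}(N)/\Q$ with $h^{0}(L)\ge r+1$. Then
$$
\deg L\cdot\sum_{i=0}^{r}4^{i}\ \ge\ \frac{\mu_{N}}{12}\sum_{i=0}^{r}(r-i)4^{i}.
$$
In particular, $\deg L\ge\mu_{N}/60$ if $h^{0}(L)\ge2$, and $\deg L\ge9\mu_{N}/340$ if $h^{0}(L)\ge4$.
\end{Lemma}

\begin{proof}
The curve $X_{1}(N)$ has a smooth proper model over $\Z[1/N]$ with geometrically connected fibers. The bundle $L$ extends to this model. Specialization preserves its degree and does not decrease $h^{0}$, so we may work on the fiber $X$ over $\overline{\F}_{2}$.

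The only supersingular elliptic curve over $\overline{\F}_{2}$ is $E_{0}\colon y^{2}+y=x^{3}$. Its $24$ automorphisms act freely on its $2\mu_{N}$ points of order $N$, so $X$ has $\mu_{N}/12$ supersingular points. The $4$-power Frobenius endomorphism of $E_{0}$ is multiplication by $-2$. Let $\Phi\colon X\to X$ be the $4$-power Frobenius morphism followed by the diamond operator $\langle-2\rangle^{-1}$. Then $\Phi$ is a purely inseparable $\overline{\F}_{2}$-morphism of degree $4$ that fixes every supersingular point.

Choose linearly independent sections $s_{0},\ldots,s_{r}$ of $L$, and consider
$$
\Delta=\det\big((\Phi^{i})^{*}s_{h}\big)_{0\le i,h\le r}\in H^{0}\Big(X,\ \bigotimes_{i=0}^{r}(\Phi^{i})^{*}L\Big).
$$
The bundle on the right has degree $\deg L\cdot\sum_{i=0}^{r}4^{i}$.

We claim that $\Delta\ne0$. Let $f_{h}=s_{h}/s_{0}$, and let $\sigma=\Phi^{*}$ act on the function field of $X$. Since $\sigma$ multiplies degrees by $4$, it fixes only the constants. If $\Delta=0$, let $m\ge1$ be least with $\det(\sigma^{i}f_{h})_{0\le i,h\le m}=0$. Then there are functions $c_{h}$ such that
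$$
\sigma^{i}f_{m}=\sum_{h<m}c_{h}\,\sigma^{i}f_{h},\qquad 0\le i\le m.
$$
Apply $\sigma$ to the equation with index $i-1$ and subtract the one with index $i$. This gives $\sum_{h<m}(\sigma c_{h}-c_{h})\sigma^{i}f_{h}=0$ for $1\le i\le m$. The determinant of this system is the image under $\sigma$ of $\det(\sigma^{i}f_{h})_{0\le i,h<m}$, which is nonzero. So each $c_{h}$ is constant. The equation with $i=0$ now contradicts the independence of the sections, and the claim follows.

Since $\Phi^{*}$ is $\overline{\F}_{2}$-linear, a change of basis in the span of the $s_{h}$ multiplies $\Delta$ by a nonzero constant. At a given supersingular point, we may thus assume that $s_{h}$ vanishes to order at least $h$. Then $(\Phi^{i})^{*}s_{h}$ vanishes there to order at least $4^{i}h$. By the rearrangement inequality, each term of $\Delta$ vanishes to order at least $\sum_{i=0}^{r}(r-i)4^{i}$. Counting the zeros of $\Delta$ proves the inequality. For $r=1$ it reads $5\deg L\ge\mu_{N}/12$, and for $r=3$ it reads $85\deg L\ge27\mu_{N}/12$.
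\end{proof}

To pass from linear systems to points, we use the following part of a theorem of Kadets and Vogt. For an elliptic curve $A$, let $H$ be the class in $\Sym^{2}A$ of the curve of divisors containing a given point, and let $F$ be the class of a fiber of the sum map $\Sym^{2}A\to A$. Thus $H^{2}=H\cdot F=1$ and $F^{2}=0$.

\begin{Lemma}[Kadets--Vogt {\cite[Theorem 1.4 and Definition 5.1]{KV}}]\label{kv}
Let $X/\Q$ be a smooth, projective, geometrically integral curve with $\delta(X)=d$ and $\Q$-gonality greater than $d$. Then one of the following holds over $\Q$.
\begin{enumerate}[(1)]
\item The curve $X$ is a cover of degree $d$ of an elliptic curve.
\item There is a covering $\phi\colon X\to Y$ of degree at least $2$ with $d=\delta(Y)\deg\phi$.
\item The curve $X$ is birational to a Debarre--Fahlaoui curve, that is, to a curve of numerical class $(d+m)H-mF$ with $1\le m\le d$ on $\Sym^{2}A$, for an elliptic curve $A$.
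\item There is a point $D$ of degree $d$ on $X$ with $\dim|2D|\ge3$.
\end{enumerate}
\end{Lemma}

\begin{Corollary}\label{tri}
Let $X/\Q$ be a smooth, projective, geometrically integral curve with $\delta(X)=d$. Then $X$ has at least one of the following, defined over $\Q$:
\begin{enumerate}[(a)]
\item a nonconstant map to $\mathbb{P}^{1}$ of degree at most $d$;
\item a nonconstant map to an elliptic curve of degree at most $2d$;
\item a line bundle of degree $2d$ with $h^{0}\ge4$.
\end{enumerate}
\end{Corollary}

\begin{proof}
We argue by induction on $d$. If (a) fails, then Lemma \ref{kv} applies. Case (1) gives (b), and case (4) gives (c). In case (3), the sum map restricts to a map $X\to A$ of degree $((d+m)H-mF)\cdot F=d+m\le2d$, which gives (b). In case (2), the corollary holds for $Y$ because $\delta(Y)<d$, and each of (a), (b), (c) pulls back along $\phi$.
\end{proof}

The next lemma excludes case (b) at squarefree levels and is needed only for Theorem \ref{mainth2}. It combines the usual lower bound for the modular degree \cite{Wa} with the quadratic form on degeneracy maps used by Derickx and Orli\'c \cite{DO}.

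\begin{Lemma}\label{moddeg}
There is an absolute constant $c_{0}>0$ with the following property. Let $N\ge5$ be squarefree, let $E/\Q$ be an elliptic curve of conductor $n$, and let $\pi\colon X_{1}(N)\to E$ be a nonconstant morphism over $\Q$. Then $n\mid N$ and $\deg\pi\ge c_{0}\,n^{1/7}\mu_{N}$.
\end{Lemma}

\begin{proof}
By the decomposition of $J_{1}(N)$ into newform factors, $n\mid N$, and the pullback of an invariant differential of $E$ lies in the span of the differentials
$$
\alpha_{d}=d\,f(d\tau)\,\frac{dq}{q},\qquad d\mid N/n,
$$
where $f=\sum a_{m}q^{m}$ is the newform on $\Gamma_{0}(n)$ attached to $E$. The diamond operators fix the $\alpha_{d}$. Hence $\pi\circ\langle k\rangle-\pi$ is constant for each $k$, and these constants form a finite subgroup of $E(\Q)$. This subgroup has order at most $16$ by \cite{Ma}. If $E'$ is the quotient of $E$ by it, then $\pi$ induces a morphism $\pi_{0}\colon X_{0}(N)\to E'$ over $\Q$ with
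\begin{equation}\label{pi0}
16\deg\pi\ge\tfrac12\varphi(N)\deg\pi_{0}.
\end{equation}

Let $\alpha$ be a N\'eron differential of $E'$, and write $\pi_{0}^{*}\alpha=\sum\gamma_{d}\alpha_{d}$. By the N\'eron mapping property, the pullback of $\alpha$ under any $\Q$-morphism $X_{0}(N)\to E'$ has integral $q$-expansion, as in \cite[Proposition 2]{Ed}. For $d,d'\mid N/n$, put $d*d'=dd'/\gcd(d,d')^{2}$. The Atkin--Lehner involution $w_{d}$ satisfies $w_{d}^{*}\alpha_{d'}=\alpha_{d*d'}$. So $\gamma_{d}$ is the first Fourier coefficient of $(\pi_{0}\circ w_{d})^{*}\alpha$, and $\gamma_{d}\in\Z$.

Equip differentials with the inner product $\langle\beta,\beta'\rangle=i\int\beta\wedge\overline{\beta'}$. The form $\alpha_{d}$ is the pullback of $f\,dq/q$ under the degeneracy map $\iota_{d}\colon X_{0}(N)\to X_{0}(n)$. The correspondence $\iota_{d*}\iota_{d'}^{*}$ is the Hecke operator $T_{d*d'}$ multiplied by $\prod(p+1)$, the product being over the primes that divide $N/n$ but not $d*d'$. Therefore
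$$
\langle\alpha_{d},\alpha_{d'}\rangle=\|\alpha_{1}\|^{2}\prod_{p\mid d*d'}\rho_{p},\qquad\rho_{p}=\frac{a_{p}}{p+1}.
$$
Thus the Gram matrix of the $\alpha_{d}$ is $\|\alpha_{1}\|^{2}$ times the tensor product of the matrices $\left(\begin{smallmatrix}1&\rho_{p}\\ \rho_{p}&1\end{smallmatrix}\right)$. For vectors $v,v'$ in any Euclidean lattice,
$$
\|v\|^{2}+\|v'\|^{2}+2\rho_{p}\langle v,v'\rangle\ge(1-|\rho_{p}|)\left(\|v\|^{2}+\|v'\|^{2}\right).
$$
Treating separately the case in which $v$ or $v'$ is zero, we see that tensoring with the matrix at $p$ multiplies the least nonzero value of the form by at least $\min(1,2-2|\rho_{p}|)$. By Hasse's bound, $|\rho_{p}|\le2\sqrt p/(p+1)$. This is less than $1$ for all $p$ and less than $\frac12$ for $p\ge17$. Hence $\|\pi_{0}^{*}\alpha\|^{2}\gg\|\alpha_{1}\|^{2}$, with an absolute implied constant.

Let $\psi(N)=\prod_{p\mid N}(p+1)$. The theorem of Hoffstein and Lockhart \cite{HL} gives $\|f\,dq/q\|^{2}\gg_{\epsilon}n^{1-\epsilon}$ on $X_{0}(n)$, so $\|\alpha_{1}\|^{2}\gg_{\epsilon}\psi(N)n^{-\epsilon}$. On the other hand, $|\eta(\tau)|^{24}({\rm Im}\,\tau)^{6}$ is bounded. So the minimal discriminant $\Delta_{E'}$ satisfies $|\Delta_{E'}|\,\|\alpha\|^{12}\ll1$, and $|\Delta_{E'}|\ge n$ gives $\|\alpha\|^{2}\ll n^{-1/6}$. Consequently,
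$$
\deg\pi_{0}=\frac{\|\pi_{0}^{*}\alpha\|^{2}}{\|\alpha\|^{2}}\gg\psi(N)\,n^{1/7}.
$$
The lemma follows from \eqref{pi0} and $\mu_{N}=\frac12\varphi(N)\psi(N)$.
\end{proof}

\begin{Theorem}\label{delta}
There is a constant $p_{1}\ge5$ such that
$$
\delta(X_{1}(N))\ge\frac9{680}\,\mu_{N}
$$
in each of the following cases:
\begin{enumerate}[(1)]
\item $N=5^{n}$ with $n\ge1$;
\item $N=5M$, where $M$ is squarefree and has no prime factor $p\le p_{1}$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Suppose that $d=\delta(X_{1}(N))<9\mu_{N}/680$. Then $d<\mu_{N}/60$ and $2d<9\mu_{N}/340$, so Lemma \ref{frob} excludes cases (a) and (c) of Corollary \ref{tri}. There is therefore a nonconstant map of degree less than $\mu_{N}$ from $X_{1}(N)$ to an elliptic curve $E/\Q$, and the conductor of $E$ divides $N$.

The exponent of $5$ in the conductor of an elliptic curve is at most $2$, and $X_{0}(25)$ has genus $0$. So the conductor of $E$ is not a power of $5$. This is a contradiction in case (1). In case (2), it shows that the conductor exceeds $p_{1}$, which contradicts Lemma \ref{moddeg} once $c_{0}p_{1}^{1/7}\ge1$.
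\end{proof}

\section{Applications to sporadic points}\label{apps}

By \eqref{gap} and Theorem \ref{degree},
\begin{equation}\label{small}
0<\deg D_{N}<\frac9{680}\,\mu_{N}
\end{equation}
whenever $\mu_{N}>1360\cdot17\cdot2^{\omega(N)}$. This holds for all large odd $N$ divisible by $5$. It holds for $N=5^{n}$ with $n\ge4$, since then $\mu_{N}\ge187500$. The inequalities \eqref{small} also hold for $N=125$, where $\mu_{N}=7500$ and $\deg D_{N}=90$. At any level covered by both \eqref{small} and Theorem \ref{delta}, every point of $D_{N}$ is sporadic. It remains to study the elliptic curves attached to these points.

\subsection{A proof of Theorem \ref{mainth1}}
We show that $D_{N}$ meets a cusp modulo a large prime.

\begin{Lemma}\label{pole}
Let $N=5^{n}$ with $n\ge3$. There are a point $\xi_{n}$ in the support of $D_{N}$ and a prime $\ell\equiv1\pmod{5^{n-1}}$ such that $j(\xi_{n})$ has negative valuation at a prime above $\ell$.
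\end{Lemma}

\begin{proof}
Take $(c,k)=(M,1)$, where $M=5^{n-1}$. In \eqref{uexp} we then have $b=1$, $\zeta=e(1/5)$ and $v=e(1/M)$, so
\begin{equation}\label{series}
u_{M,1}=u_{0}\left(1-(\zeta-\zeta^{-1})(v-v^{-1})q+O(q^{2})\right)\in\Z[\tfrac15,v][[q]],\qquad u_{0}=-\zeta^{-3}\frac{1-\zeta v}{1-\zeta^{-1}v}.
\end{equation}
The coefficient of $q$ is a unit of $\Z[\frac15,v]$. With $\varepsilon=1+\zeta+\zeta^{-1}=(1+\sqrt5)/2$, one finds that
\begin{equation}\label{const}
1+u_{0}=\frac{\zeta^{-2}(\zeta-1)}{1-\zeta^{-1}v}\,(\varepsilon-v).
\end{equation}

Put $m=M/5\ge5$. The norm of $\varepsilon-v$ from $\Q(v)$ to $\Q(\zeta)$ is $\varepsilon^{m}-\zeta$. Its norm to $\Q$ is therefore
\begin{equation}\label{norm}
|\varepsilon^{m}-\zeta|^{2}\,\left|(-\varepsilon)^{-m}-\zeta^{2}\right|^{2}\ge(\varepsilon^{5}-1)^{2}(1-\varepsilon^{-5})^{2}>1.
\end{equation}
Also $\varepsilon-v\equiv2$ modulo the prime of $\Z[v]$ above $5$. Hence $\varepsilon-v$ lies in a prime $\lambda$ of $\Z[v]$ with residue characteristic $\ell\ne5$. Modulo $\lambda$, the element $\varepsilon$ has order $M$ and lies in $\F_{\ell^{2}}$. So $\ell\equiv\pm1\pmod5$. It follows that $\varepsilon$ lies in $\F_{\ell}$, and that $\ell\equiv1\pmod M$.

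By \eqref{series} and \eqref{const}, the series $1+u_{M,1}$ has $\lambda$-integral coefficients. Its constant term is nonzero and divisible by $\lambda$, and its linear coefficient is a $\lambda$-adic unit. By Hensel's lemma, it has a zero $q_{0}\ne0$ in the maximal ideal of the completion of $\Z[v]$ at $\lambda$. Extend the corresponding embedding to $\Q(e(1/N))\to\overline{\Q}_{\ell}$. The Tate curve with parameter $q_{0}$, together with the point $e(1/N)q_{0}^{1/5}$ of order $N$, is a noncuspidal $\overline{\Q}_{\ell}$-point of $X_{1}(N)$. The value of $u$ there is obtained by substituting $q_{0}$ into the expansion \eqref{series}, so it is $-1$. This point lies over a closed point $\xi_{n}$ of $D_{N}$, and its $j$-invariant has absolute value $|q_{0}|^{-1}>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainth1}]
The point $\xi_{n}$ of Lemma \ref{pole} is sporadic by \eqref{small} and Theorem \ref{delta} (1). Since $j(\xi_{n})$ is not an algebraic integer, the corresponding elliptic curve has no CM.

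For an elliptic curve over $\overline{\Q}$, consider the set of rational primes lying below a place of potentially multiplicative reduction. This set is finite, and it is unchanged by isogenies and by Galois conjugation. For the curve attached to $\xi_{n}$, it contains a prime greater than $5^{n-1}$. These curves therefore lie in infinitely many isogeny classes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lifts}]
For $k\ge0$, consider the maps $X_{1}(5^{n+k})\to X_{1}(5^{n})$ given by
$$
(E',P')\mapsto(E',5^{k}P')\qquad\text{and}\qquad(E',P')\mapsto(E'/\langle5^{n}P'\rangle,P').
$$
They are defined over $\Q$ and are induced by $\tau\mapsto\tau$ and $\tau\mapsto5^{k}\tau$. Each has degree $25^{k}=\mu_{5^{n+k}}/\mu_{5^{n}}$. By \eqref{small}, a closed point above $\xi_{n}$ under either map has degree less than $9\mu_{5^{n+k}}/680$, so it is sporadic by Theorem \ref{delta} (1). The first map gives the first assertion.

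Fix a curve $E/\overline{\Q}$ attached to $\xi_{n}$. The second map gives, for every $k$, a curve $E_{k}'$ with sporadic $j$-invariant and a cyclic isogeny $E_{k}'\to E$ of degree $5^{k}$. Since $E$ has no CM, the degree of a cyclic isogeny to $E$ is determined by its source. The curves $E_{k}'$ are therefore pairwise nonisomorphic.
\end{proof}

\subsection{A proof of Theorem \ref{mainth2}}
The cusp used in Lemma \ref{pole} requires $25\mid N$. For squarefree levels we instead place the points of $D_{N}$ in the family \eqref{fam}.

\begin{Lemma}\label{family}
Let $N=5M$ with $M>5$ odd, and let $(E,P)$ be a geometric point of $D_{N}$. Then there are $s\in\overline{\Q}$ and an isomorphism $E\cong E_{s}$ that takes $MP$ to $(0,0)$ and $5P$ to $(-1,s)$.
\end{Lemma}

\begin{proof}
The point $Q=MP$ has order $5$. In Tate normal form, $E$ is $y^{2}+(1-t)xy-ty=x^{3}-tx^{2}$ for some $t\ne0$, and $Q=(0,0)$. Let $g=(1+x)y-x^{2}$. For a variable point $W$ on $E$, direct computation gives $g(W)g(-W)=-x(W)^{5}$. Since $g(-Q)=t\ne0$, the divisor of $g$ is $5(Q)-5(O)$. Thus $-g(-W)/g(W)$ has divisor $5(-Q)-5(Q)$ and takes the value $1$ at $O$.

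Now write $(E,P)=(\C^{\times}/q^{\Z},z)$ with $z^{N}=q^{c}$, and put $\beta=z^{M}$. Consider
$$
h(w)=w^{2c-5}\left(\frac{\Theta(\beta w)}{\Theta(\beta/w)}\right)^{5}.
$$
By \eqref{theta}, $h(qw)=q^{2c-5}(q/\beta^{2})^{5}h(w)=h(w)$. So $h$ is a function on $E$ with divisor $5(-Q)-5(Q)$ and $h(1)=1$. It must equal $-g(-W)/g(W)$. By \eqref{defu}, $u^{5}=h(z^{5})$. Hence $u=-1$ implies, for $W=5P$, that
$$
0=g(W)-g(-W)=\big(1+x(W)\big)\big(y(W)-y(-W)\big).
$$
The point $W$ has odd order $M>5$, so $x(W)=-1$. Substituting $W=(-1,s)$ into the equation of $E$ gives $t=-(s^{2}-s+1)$.
\end{proof}

We use three known facts about the absolute logarithmic height. They are combined in the same way, in much greater generality, by Habegger \cite{Ha}.

\begin{Lemma}\label{heights}
The following hold.
\begin{enumerate}[(1)]
\item {\rm(Silverman \cite{Si})} For a non-torsion section of a non-isotrivial elliptic surface over $\mathbb{P}^{1}_{\overline{\Q}}$, the parameters at which the section specializes to a torsion point of a smooth fiber have bounded height.
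\item {\rm(Poonen \cite{Po})} There are only finitely many CM $j$-invariants of bounded height.
\item {\rm(Szpiro--Ullmo \cite{SU})} A $\overline{\Q}$-isogeny class without CM contains only finitely many $j$-invariants of bounded height.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{mainth2}]
The family \eqref{fam} is not isotrivial, since $t$ is a coordinate on $X_{1}(5)$. By \eqref{small} and Lemma \ref{family}, the section $(-1,s)$ specializes to points of arbitrarily large finite order, so it is not a torsion section. By Lemma \ref{heights} (1), the parameters $s$ arising from all of the divisors $D_{N}$ have bounded height. The same is then true of the numbers $j(E_{s})$.

Each $j$-invariant comes from finitely many $s$, and $s$ determines $N$, because $(-1,s)$ has order $N/5$. By Lemma \ref{heights} (2), only finitely many $D_{N}$ contain a CM point. By Lemma \ref{heights} (3), each non-CM isogeny class meets only finitely many $D_{N}$.

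Choose $p_{0}\ge p_{1}$ so that, for all odd $N=5M$ with $M>p_{0}$, the inequalities \eqref{small} hold and $D_{N}$ contains no CM point. For $N$ as in the theorem, any point of $D_{N}$ is then a noncuspidal point without CM, and it is sporadic by Theorem \ref{delta} (2). Finally, the squarefree integers with no prime factor $p\le p_{0}$ have positive density.
\end{proof}

The height bound in this proof, together with Northcott's theorem, also shows that the degrees of the $j$-invariants of the points of $D_{N}$ tend to infinity with $N$.

\section{Discussion of small levels}\label{comp}

Formula \eqref{exact} can be evaluated by hand at small levels, and its terms with $5\nmid c$ add up to the degree of $u$. The results are listed in Table \ref{tab}. The tables of van Hoeij \cite{vH} were obtained by a computer search and cover $N\le80$. For each $N\le75$ below, they record a function of degree $\deg u$ and a noncuspidal place of degree $\deg D_{N}$ on $X_{1}(N)$. This agreement is a check on Lemma \ref{orders} and is not used in any proof.

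\begin{table}[h]
\centering
\begin{tabular}{c|cccccc}
\toprule
$N$ & 35 & 45 & 55 & 65 & 75 & 125\\
\midrule
$\mu_{N}$ & 576 & 864 & 1440 & 2016 & 2400 & 7500\\
$\deg u$ & 12 & 18 & 30 & 42 & 45 & 150\\
$\deg D_{N}$ & 8 & 10 & 18 & 26 & 25 & 90\\
\bottomrule
\end{tabular}
\medskip
\caption{Degrees of the unit $u$ and of the divisor $D_{N}$}
\label{tab}
\end{table}

The first case of Theorem \ref{mainth1} is $N=125$. Theorem \ref{delta} gives $\delta(X_{1}(125))\ge100$. The norm in \eqref{norm} is the norm from $\Q(\sqrt5)$ to $\Q$ of $\varepsilon^{10}-\varepsilon^{4}+1=33+52\varepsilon$, which is $101$. Thus $X_{1}(125)$ has a sporadic point of degree at most $90$ whose $j$-invariant is non-integral at a prime above $101$.

\end{document}
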